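\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}[lem]{Definition}
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title{Virtually Special Free-by-Cyclic Groups with Polynomially Growing Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which free-by-cyclic groups with polynomially growing monodromy
are virtually special. Such a group virtually embeds in a right angled Artin
group if and only if it acts properly by semisimple isometries on a complete
CAT(0) space, if and only if an explicit finite system of linear equations and
inequalities has a solution. In particular the CAT(0) examples are all
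virtually special. This answers a question of Brady and Soroko for the
free-by-cyclic groups which are not relatively hyperbolic.
\end{abstract}

\section{Introduction}

Agol's theorem \cite{ag}, building on work of Wise, says that a cocompactly
cubulated word hyperbolic group is virtually special. Here this term will mean
that some finite index subgroup embeds in a finitely generated right angled
Artin group (RAAG), so the associated special cube complex need not be compact.
By Hagen and Wise \cite{hw} the theorem covers every word hyperbolic group of
the form $F\rtimes_\alpha\Z$, where $F$ is free of finite rank.

Button and Kropholler \cite{bk} asked how much of this survives without
hyperbolicity. They produced non-positively curved square complexes whenever
$F$ has rank 2, but in rank 3 Gersten's group \cite{ger} does not even embed in
a CAT(0) group. They also proved that $F\rtimes_\alpha\Z$ is not relatively
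hyperbolic when $\alpha$ is polynomially growing, and by \cite{dl,gh} these are
the only free-by-cyclic groups which fail to be so. Thus they occupy the place
that graph manifolds have among 3-manifolds.

For graph manifolds there is a complete answer: Liu \cite{liu} showed that an
aspherical one is virtually special exactly when it is non-positively curved.
Brady and Soroko \cite{bs} asked whether every CAT(0) free-by-cyclic group
virtually embeds in a RAAG. Wu and Ye \cite{wy} proved this for tubular
free-by-cyclic groups with one vertex, and showed that one cannot expect the
cubulation to be cocompact. Criteria for a tubular group to be virtually special
are given by Woodhouse \cite{wo} and by Merladet Urig\"uen and Minasyan
\cite{mm}, and further CAT(0) examples by Lyman \cite{ly} and Delage \cite{de}.
Linearity does not detect the distinction, since Wise \cite{wlin} has recently
shown that Gersten's group is linear.

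In this paper we prove the analogue of Liu's theorem for all polynomially
growing automorphisms, of any rank and any degree. Theorem \ref{main} states
that for these groups it is equivalent to be virtually special, to act freely
on a finite dimensional CAT(0) cube complex, to act properly and semisimply on
a complete CAT(0) space, to be virtually RFRS, and to have all cyclic subgroups
as virtual retracts. The only obstruction is a finite linear system attached to
the linearly growing part of $\alpha$. We do not treat the exponentially growing
automorphisms whose mapping torus is not word hyperbolic.

In Section 2 we describe the usual hierarchy of such a group, together with the
linear system. Section 3 shows that it is enough for the vertex groups at each
stage of the hierarchy to be virtual retracts. In Section 4 we turn this into
the problem of matching certain finitely supported measures across the edge
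groups. The CAT(0) hypothesis only matches second moments, and the main point of
Section 5 is to improve this to exact equality, by starting from Gaussian
measures and correcting them. Section 6 deals with higher degree, where the
finite covers that we need are found using the Lov\'asz local lemma. The main
theorem and some applications, among them the hydra groups, are in Section 7.

\section{Splittings in the polynomially growing case}

\subsection{Preliminaries}

Throughout, $G=F\rtimes_\alpha\Z$ with $\alpha$ polynomially growing, and
$\chi:G\to\Z$ is the projection. Actions on trees are without inversions.

After replacing $\alpha$ by a positive power, and so $G$ by a finite index
subgroup, we can represent $\alpha$ by a completely split relative train track
map $f:\Theta\to\Theta$. We write $f_\#$ for $f$ followed by tightening, and a
Nielsen path is one fixed by $f_\#$. As the growth is polynomial,
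\cite[Section 4]{fh} gives the following.

\begin{itemize}
\item Every vertex is fixed. The edges can be ordered and oriented so that
$f(E)=Eu_E$, where $u_E$ is a closed path in earlier edges, and the paths
$u_Ef_\#(u_E)\cdots f_\#^{n-1}(u_E)$ are reduced. We call $E$ \emph{fixed} if
$u_E$ is trivial and \emph{linear} if $u_E$ is a non trivial Nielsen path.
\item A reduced edge path fixed by some $f_\#^n$ is a concatenation of fixed
edges and paths $Ew\bar E$, with $E$ linear and $w$ a Nielsen path in earlier
edges.
\end{itemize}

Give fixed edges degree 0 and linear edges degree 1. Give any other edge $E$
degree one more than the largest degree of an edge in $u_E$. Let $\Theta_d$
consist of all the vertices and the edges of degree at most $d$. Then $f$
restricts to a homotopy equivalence of each component of $\Theta_d$, and we call
the fundamental groups of the resulting mapping tori the \emph{pieces of level
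$d$}. Those of level 1 are the \emph{linear pieces}, and $G$ is itself a piece
when $d$ is large.

Each piece will be equipped with an action on a tree. For a linear piece the
monodromy is unipotent of at most linear growth, and we use the following
description; see \cite[Proposition 5.2.2]{am} and \cite{dt}.

\begin{prop}\label{lin}
A linear piece $H$ is either $(F\cap H)\times\langle t\rangle$, which we regard
as a single block acting on a point, or it acts cocompactly on a bipartite tree
as follows. The stabilisers of one class of vertices, the \emph{blocks}, are
$B=F_B\times\langle t_B\rangle$, where $F_B\leq F$ is non abelian of finite rank
and $\chi(t_B)=1$. The stabilisers of the others, the \emph{tori}, are copies of
$\Z^2$. The stabiliser of an edge joining $B$ to $T$ is
$T=\langle a\rangle\times\langle t_B\rangle$, with $\langle a\rangle$ maximal
cyclic in $F_B$. Distinct edges at a block have distinct stabilisers, and
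distinct blocks adjacent to a torus have distinct elements $t_B$.
\end{prop}

For an edge $e$ of the quotient graph joining $B$ to $T$, we write $a_e,t_e$ for
this basis of $T$. The $a_e$ at a given block generate pairwise non conjugate
maximal cyclic subgroups of $F_B$. The $t_e$ at a given torus are pairwise non
proportional, as they are distinct and $\chi(t_e)=1$. Two tori adjacent to $B$
meet in $\langle t_B\rangle$, so three consecutive tori along a geodesic have
trivial intersection.

Now let $d\geq2$, and let $t_p$ be the loop in the mapping torus through the
vertex $p$. An edge $E$ of degree $d$ from $p$ to $q$ contributes the relation
$E^{-1}\sigma_EE=\tau_E$, where
\[\sigma_E=t_p,\qquad \tau_E=t_qu_E^{-1},\qquad \chi(\sigma_E)=\chi(\tau_E)=1.\]
So a piece of level $d$ splits over infinite cyclic groups, one for each of its
edges of degree $d$, and the vertex groups are pieces of level $d-1$. We equip
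it with the Bass--Serre tree of this splitting.

\begin{lem}\label{tau}
Let $E,E'$ have degree $d\geq2$.\\
(i) If $g\tau_E^ng^{-1}=\tau_{E'}^n$ in a piece of level $d-1$ and $n\geq1$,
then $E=E'$ and $g\in\langle\tau_E\rangle$.\\
(ii) In the trees of their pieces of level $d-1$, the element $\sigma_E$ is
elliptic and $\tau_E$ is loxodromic.
\end{lem}
\begin{proof}
For (i), multiply $g$ by a power of $\tau_E$ so that $\chi(g)=0$. Then $g$ is
given by a reduced path $\gamma$ in $\Theta_{d-1}$, and $E'\gamma\bar E$ is
fixed by $f_\#^n$. As $E'$ is neither fixed nor linear this path cannot be
reduced, so $E=E'$ and $\gamma$ is trivial.

For (ii), suppose first that $d\geq3$. Then $t_p$ and $t_q$ fix vertices, and
\[\tau_E^{-n}t_q^n=u_Ef_\#(u_E)\cdots f_\#^{n-1}(u_E).\]
Each of the $n$ factors contains an edge of degree $d-1$, since $f_\#$ permutes
the paths in $\Theta_{d-2}$. Hence $\tau_E$ has unbounded orbits.

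Let $d=2$. An element of a non cyclic block commutes with a non trivial element
of $F$, so $\tau_E$ lies in no block by (i) and is loxodromic. If the tree of the
piece containing $t_p$ is not a point, we can follow fixed edges from $p$ to an
end of a linear edge $L$. Using $u_L$ or $Lu_L\bar L$ we get a non trivial closed
Nielsen path at $p$, so $t_p$ lies in a copy of $\Z^2$. As axes have trivial
pointwise stabilisers, $t_p$ is elliptic.
\end{proof}

\subsection{Flat structures}

\begin{defn}
A \emph{flat structure} on a linear piece consists of an inner product on
$T\otimes\R$ for each torus of the quotient graph and a homomorphism
$\gamma_B:B\to\R$ for each block, such that
\[\gamma_B(g)=\langle t_e,g\rangle\quad\mbox{for all }g\in T\]
whenever the edge $e$ joins $B$ to $T$.
\end{defn}

These equations are linear with integer coefficients. They are preserved on
adding $m\chi\otimes\chi$ to every form and $m\chi$ to every $\gamma_B$, so
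positive definiteness can be replaced by the linear inequalities
$\langle a_e,a_e\rangle>0$. In particular if there is a flat structure then
there is a rational one.

The next result is Gersten's argument \cite{ger} in general form. Similar
equations govern non-positive curvature for graph manifolds \cite{bsv}.

\begin{prop}\label{nec}
If a linear piece acts by semisimple isometries on a complete
\textnormal{CAT(0)} space $X$, with every $a_e$ hyperbolic, then it has a flat
structure.
\end{prop}
\begin{proof}
Replace $X$ by $X\times\R$, acting on the second factor through $\chi$. Each
torus $T$ now acts properly, so it translates a Euclidean plane
\cite[II.7.1]{bh} and this gives the inner product. The block $B$ preserves the
splitting $\mathrm{Min}(t_B)=Y\times\R$ and acts on $\R$ by translations
\cite[II.6.8]{bh}. Let $\gamma_B$ be this translation multiplied by the
translation length of $t_B$. The plane of an adjacent torus is a union of axes
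of $t_B$, which gives the required equation.
\end{proof}

\section{Graphs of groups with abelian edge groups}

Every RAAG embeds in a right angled Coxeter group (RACG), as does any graph
product of copies of $\Z$ and $\Z/2$. Conversely RACGs are virtually special
\cite{haw}. So we can work with finitely generated RACGs in place of RAAGs. A
subgroup generated by some of the standard generators will be called standard.

\begin{lem}\label{closed}
Let $C$ be a free abelian subgroup of finite rank in a RACG $W$. There are a
finite index subgroup $W_0$, a homomorphism $\theta$ from $W_0$ to a RACG and a
standard subgroup $P$ with $\theta^{-1}(P)=C\cap W_0$. In particular $C$ is
separable in $W$.
\end{lem}
\begin{proof}
Take a free abelian subgroup $Z$ of maximal rank subject to $C'=C\cap Z$ having
finite index in $C$. Passing to finite index, we can assume that $Z/C'$ is free
abelian. By the cubical flat torus theorem \cite[Theorem 3.6]{ww}, which applies
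to abelian subgroups not virtually contained in one of higher rank, $Z$ acts
cocompactly on a convex subcomplex $Y$ of the Davis complex. We can enlarge $Y$
to contain the vertex $1$. Let $R$ be generated by the reflections in the walls
dual to edges leaving $Y$. By the reflection argument of Scott and Haglund
\cite{hag}, the vertices of $Y$ form a strict fundamental domain for $R$ on the
vertices, and $W'=R\rtimes Z$ has finite index in $W$.

Colour a wall 1 if its reflection is in $R$ and 0 otherwise. This colouring is
$W'$-invariant. Let $W^*$ be the RACG with generators $(s,0),(s,1)$ for each
generator $s$ of $W$, where $(s,i)$ and $(s',j)$ commute when $s,s'$ are
distinct and commute. Reading labels and colours along edge paths from $1$
defines a homomorphism $W'\to W^*$. A geodesic gives a reduced word in $W^*$,
because its image in $W$ is reduced. Edges of $Y$ have colour 0, edges leaving
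$Y$ have colour 1, and $W'\cap Y=Z$. Thus $Z$ is the preimage of the subgroup
generated by the $(s,0)$.

Taking the product with $W'\to Z\to Z/C'$ and embedding $Z/C'$ in a RACG, we
express $C'$ as the preimage of a standard subgroup. Standard subgroups are
retracts, so $C'$ is separable, and hence so is $C$. Finally take $W_0\leq W'$
with $W_0\cap C=C'$.
\end{proof}

The following uses Shalen's device \cite{sh} of twisting by elements that
centralise edge groups. Compare \cite{mm} for abelian vertex groups.

\begin{prop}\label{comb}
Let $H$ be a finite graph of groups whose edge groups are free abelian of finite
rank. If some homomorphism from $H$ to a virtually special group is injective on
the vertex groups then $H$ is virtually special.
\end{prop}
\begin{proof}
Passing to finite index, we can assume that the target is a RACG. Apply Lemma
\ref{closed} to the image of each edge group. Then restrict to a finite index
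normal subgroup $N$ on which all the resulting homomorphisms are defined, and
take the product of the original map with their conjugates under coset
representatives. We obtain $\pi:N\to W$, with $W$ a RACG, that is injective on
vertex stabilisers. Moreover each edge $e$ of the tree has a conjugate $P_e$ of a
standard subgroup with $N_x\cap\pi^{-1}(P_e)=N_e$ for both ends $x$ of $e$.

Choose an oriented edge $e$ from each $N$-orbit and let $\widehat W$ be obtained
from $W$ by adjoining letters $s_e$ which commute with $P_e$. On replacing each
$s_e$ by a conjugate we see that $\widehat W$ is a graph product of copies of
$\Z$ and $\Z/2$. Put $s_{ge}=\pi(g)s_e\pi(g)^{-1}$ for $g\in N$, and give
reversed edges the inverse elements. If $e_1\cdots e_m$ is the geodesic from a
base vertex $x$ to $gx$, send $g$ to $s_{e_1}\cdots s_{e_m}\pi(g)$. This is a
homomorphism $N\to\widehat W$. A pinch in this word would give an element of
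$N_y\setminus N_e$, for an end $y$ of some $e$, which maps into $P_e$. There is
none, so the homomorphism is injective by Britton's lemma.
\end{proof}

\section{Virtual homomorphisms}

\subsection{Distributions}

A \emph{virtual homomorphism} from $H$ to a group $A$ is a homomorphism
$\rho:H\to A\wr S_n$. Thus $H$ permutes $n$ \emph{sheets}, and the stabiliser of
the sheet $i$ has a homomorphism $\rho_i$ to $A$. Up to conjugacy this is the
same as a finite cover, possibly disconnected, of a space with fundamental group
$H$, together with a conjugacy class of homomorphisms to $A$ on each component.
So we can form disjoint unions, pull back to further covers, and regard a virtual
homomorphism of a finite index subgroup as one of $H$. When $A=\Q$ we speak of a
\emph{virtual class}. Two virtual classes can be added on the fibre product of
their covers.

Let $T\leq H$ be free abelian of finite rank. A \emph{type} on $T$ is a
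homomorphism from a finite index subgroup of $T$ to $A$, where two are identified
if they are conjugate in $A$ on some smaller finite index subgroup. Each sheet
gives a type. The \emph{distribution} $D_\rho(T)$ is the sum of these $n$ types
in the rational vector space which has the non trivial types as a basis, the
trivial type counting as zero. Distributions add under disjoint union, and are
multiplied by $m$ on pulling back to an $m$-fold cover.

For a virtual class, types are elements of $\mathrm{Hom}(T,\Q)$, and so a type on
$\langle g\rangle$ is a rational number which we call a \emph{value} on $g$. For
general $A$, every type on $\langle g\rangle$ has the form
$g^m\mapsto c^{qm}$ with $c\in A$ and $q\in\Q$, and we denote it by $[c^q]$.
Given $c\in A$, we can \emph{push} a virtual class into $\langle c\rangle$ by
pulling it back until it is integral and then sending $1$ to $c$. Up to a positive
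multiple, this replaces each value $q$ in the distribution by $[c^q]$.

Now let $H$ be a piece with its splitting. A \emph{family} $\rho$ is a choice of
virtual homomorphism to $A$ for each vertex group. Its \emph{defect}
$\partial\rho$ has a coordinate for each oriented edge of a fixed orientation of
the quotient graph, namely the difference of the two distributions on the edge
group. The non negative rational multiples of defects form a convex cone $K_A$.
Matching distributions in this way is in the spirit of Wise's equitable sets
\cite{wtub}.

\begin{lem}\label{glue}
Let $\pi:H_v\to A$ be a homomorphism from a vertex group, regarded as a family
that is trivial at the other vertices. If $-\partial\pi\in K_A$ then $\pi$
\emph{virtually extends}, meaning that some finite index subgroup $H'$ has a
homomorphism to $A$ which agrees with $\pi$ on $H'\cap H_v$.
\end{lem}
\begin{proof}
The hypothesis gives a family of zero defect that contains $\pi$ as a component.
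Add trivial sheets until all members have the same number of sheets. Then for
each edge group $T$ the sheets on the two sides can be matched so as to preserve
type. Choose $m$ such that each $mT$ fixes all these sheets, with matched sheets
giving conjugate homomorphisms on $mT$.

We have $T=\langle a\rangle\times\langle t\rangle$, with $\chi(t)=1$ and $a\in F$
possibly trivial. Some characteristic finite index subgroup $F_0$ of $F\cap H$
meets $\langle a\rangle$ inside $\langle a^m\rangle$, and then
$F_0\langle t^m\rangle$ meets $T$ inside $mT$. Hence there is a finite index
normal subgroup $L$ of $H$ with $L\cap T\leq mT$ for every edge group.

Pull back the whole family by taking the product with the $H$-set $H/L$. Every
orbit of $T$ now has stabiliser $L\cap T$. The conjugacy class of the homomorphism
on $L\cap T$ is constant along the orbit, as $T$ is abelian, and it determines
the restriction of the virtual homomorphism to that orbit up to conjugacy. So the
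two restrictions to $T$ are conjugate in the wreath product. The family therefore
assembles into a virtual homomorphism of $H$, and we take $H'$ to be the
stabiliser of a sheet lying over $\pi$.
\end{proof}

Inducing such an extension gives a homomorphism $H\to A\wr S_n$ whose kernel
meets $H_v$ inside $\ker\pi$. The proof also shows that $H$ induces the full
profinite topology on its edge groups.

Let $\D$ be the space of distributions on an infinite cyclic group and let
$M\leq\D$ be spanned by the elements $[c^q]-q[c]$. Then $\D/M$ is the space of
homogenised 1-chains familiar from stable commutator length \cite{cal}. Let
$h:\D\to H_1(A;\Q)$ send $[c^q]$ to $q$ times the class of $c$.

\begin{lem}\label{pants}
(i) Modulo $M$, every element of $\ker h$ is a non negative rational combination
of sums $[c_1]+[c_2]+[c_3]$ with $c_1c_2c_3=1$.\\
(ii) If $J$ is finitely generated and $\pi:J\to A$ is a homomorphism, there are
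$m>0$ and a virtual homomorphism $\rho$ of $J$ such that
$m[\pi(g)]+D_\rho(g)\in\ker h$ for all $g\in J$.
\end{lem}
\begin{proof}
Modulo $M$ and these sums, $c\mapsto[c]$ is a homomorphism whose image spans. So
$M$ and the sums span $\ker h$. Modulo $M$ the negative of such a sum is
$[c_3^{-1}]+[c_2^{-1}]+[c_1^{-1}]$, which has the same form. This gives (i). For
(ii), write the homology class of $\pi(g)^{-1}$ as
$\sum_i\lambda_i(g)h[c_i]$ with $\lambda_i\in\mathrm{Hom}(J,\Q)$. Push each
$\lambda_i$ into $\langle c_i\rangle$ and take a disjoint union of suitable
multiples.
\end{proof}

\subsection{Prescribing one element}

Suppose that $J$ acts cocompactly on a tree $\T$. We call loxodromic elements
$g_1,\ldots,g_k$ \emph{separated} if there is a finite index subgroup $J'$ with
the following properties. Every translate of the axis of each $g_j$ immerses in
$Y=J'\backslash\T$ and winds round an embedded cycle. Two translates which wind
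round the same cycle belong to the same $g_j$ and wind in the same direction.

Given finitely many reduced cyclic paths in a finite graph, none a proper power,
M.\,Hall's theorem provides a finite regular cover in which all their elevations
are embedded. In particular, generators of pairwise non conjugate maximal cyclic
subgroups of a free group are separated with respect to its Cayley tree. The next
lemma is a relative of Wise's omnipotence \cite{womn}. It is important that (ii)
controls all of the sheets.

\begin{lem}\label{one}
Let $g_1,\ldots,g_k$ be separated and fix $j$. Each of the following can be
arranged by a virtual homomorphism $\rho$ which has only trivial types on
elliptic elements and on the $g_i$ with $i\neq j$.\\
(i) Given $c_1\cdots c_n=1$ in $A$, the distribution $D_\rho(g_j)$ is a positive
multiple of $\sum_i[c_i^q]$ for some $q>0$.\\
(ii) Given a finitely supported rational probability measure on $\Q$ with mean
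zero, $\rho$ is a virtual class whose value on $g_j$ at a uniformly random sheet
has this law.
\end{lem}
\begin{proof}
Let $\ell\subset Y$ be one of the cycles of $g_j$, oriented by $g_j$, and let $e$
be an edge of $\ell$. Let $\psi$ be the integral cochain $|\ell|e^*-\ell^*$, where
$\ell^*$ is the sum of the duals of the edges of $\ell$. Then $\psi(\ell)=0$. Any
other embedded cycle $\ell'$ through $e$, oriented by $e$, shares fewer than
$|\ell|$ edges with $\ell$ and so has $\psi(\ell')>0$. Let $m$ be a common
multiple of these numbers, and form the $mn$-fold cyclic cover of $Y$ given by
$\psi$.

Index the lifts $e_r$ of $e$ by $r\in\Z/mn$. The cycle $\ell$ has $mn$ lifts, one
through each $e_r$. An elevation of $\ell'$ runs once through those $e_r$ with $r$
in a residue class modulo $\psi(\ell')$, in increasing cyclic order.

For (i), label $e_{mi}$ by $c_i$ and every other edge by $1$. An elevation of
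$\ell'$ reads either nothing or a cyclic permutation of $c_1\cdots c_n$, and cycles
missing $e$ read nothing. The labels define a virtual homomorphism of $\pi_1Y$,
hence of $J'$ and of $J$. It is as required, with $q$ the translation length of
$g_j$ divided by $|\ell|$.

For (ii), let the measure be uniform on a list $y_1,\ldots,y_n$ with sum zero.
Label $e_r$ by $y_i/q$ for $mi\leq r<m(i+1)$. Again the elevations of $\ell'$ read
zero, and now the lifts of $\ell$ take each $y_i$ equally often. Do this for every
cycle $\ell$ of $g_j$ and add the resulting virtual classes of $J'$.
\end{proof}

\section{The linear case}

Fix a linear piece with a rational flat structure, whose tree is not a point. For
a torus $T$ let $\Lambda_T=\mathrm{Hom}(T,\Z)$, a lattice in the Euclidean plane
dual to $T\otimes\R$. Put $\kappa_B=\gamma_B(t_B)$ and
$\beta_B=\gamma_B/\kappa_B$.

Let $e$ join $B$ to $T$, so that $\kappa_B=|t_e|^2$. Write $\beta_e$ for the
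restriction of $\beta_B$ to $T$, and define $\lambda_e\in\Lambda_T$ by
$\lambda_e(a_e)=1$, $\lambda_e(t_e)=0$. Then $\beta_e$ is orthogonal to
$\lambda_e$ and has length $\kappa_B^{-1/2}$. Each $\xi\in\Lambda_T$ can be
written
\[\xi=u\beta_e+x_e(\xi)\lambda_e,\qquad u=\xi(t_e)\in\Z,\]
and for fixed $u$ the number $x_e(\xi)$ runs through a coset of $\Z$ in $\Q$.

A \emph{weighting} is a collection of finitely supported functions
$\mu_T:\Lambda_T\to\R$ and $\nu_B:\Z\to\R$. Its two \emph{errors} at $(e,u)$ are
\begin{equation}\label{err}
\sum_{\xi(t_e)=u}\mu_T(\xi)-\nu_B(u)\qquad\mbox{and}\qquad
\sum_{\xi(t_e)=u}x_e(\xi)\mu_T(\xi).
\end{equation}
We say that these have \emph{radius} $|u|\kappa_B^{-1/2}$. The \emph{size} of a
collection of errors is the sum of their moduli.

\begin{lem}\label{gauss}
Given a finite subset of each $\Lambda_T$, there is a non negative rational
weighting with no errors which is positive on these subsets.
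\end{lem}
\begin{proof}
Constants below depend only on the flat structure and the given subsets. We first
show that errors can be moved towards the origin by adding non negative weights.

Fix $B$ and $u$, of radius $r$, and let $\eta$ be the size of the errors at the
$(e,u)$ for $e$ incident to $B$. Add $2\eta$ to $\nu_B(u)$. For each such $e$ take
the two points $\xi_\pm$ with $\xi_\pm(t_e)=u$ and $\pm x_e(\xi_\pm)\in[1,2)$. To
cancel the first error at $(e,u)$ we must put a total weight between $\eta$ and
$3\eta$ on these points. As the second error has modulus at most $\eta$, we can
divide this weight between $\xi_+$ and $\xi_-$ so as to cancel that too.

This creates new errors at the other edges $e'$ incident to the same torus. As
$\xi_\pm$ is within bounded distance of $u\beta_e$, they have size at most
$C(1+r)\eta$ and radius at most $\theta r+C$. Here $\theta<1$ bounds the modulus
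of the cosine of the angle between $t_e$ and $t_{e'}$. Choose $r_0$ so that
$\theta r+C\leq\frac12(1+\theta)r$ for $r\geq r_0$. Suppose that all errors have
radius at most $R$. After $O(\log R)$ rounds of correcting those of radius greater
than $r_0$, all errors have radius at most $r_0$, and their size has been
multiplied by at most $\exp(O(\log^2R))$.

The errors of radius at most $r_0$ lie in a finite dimensional space. Those which
arise from some weighting form a subspace. Choosing preimages of a basis, we get
a fixed finite set $S$ of points of the $\Lambda_T$ and the copies of $\Z$ with
this property: if the errors of a weighting have radius at most $r_0$ and size
$\eta$, they can be cancelled by changing the weights on $S$ by at most $C\eta$.
We enlarge $S$ to contain the given subsets.

Now let $s$ be large, let $v_T$ be the covolume of $\Lambda_T$, and consider
\[\mu_T(\xi)=\frac{v_T}{s}\exp\Big(-\frac{\pi|\xi|^2}{s^2}\Big),\qquad
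\nu_B(u)=\kappa_B^{-1/2}\exp\Big(-\frac{\pi u^2}{\kappa_Bs^2}\Big).\]
We have $|\xi|^2=u^2/\kappa_B+x_e(\xi)^2|\lambda_e|^2$ and
$v_T=|\lambda_e|\kappa_B^{-1/2}$. So Poisson summation in the variable $x_e$ shows
that both expressions in (\ref{err}) are $O(e^{-cs^2}\nu_B(u))$ for some $c>0$.
Truncate $\mu_T$ to $|\xi|\leq s^2$ and $\nu_B$ to radius $s^2$. This gives a
weighting whose errors have radius at most $s^2$ and, after decreasing $c$, size
$O(e^{-cs^2})$.

Move these errors inwards as above. The remaining size is
$\exp(-cs^2+O(\log^2s))$, whereas the weights on $S$ are at least a constant times
$1/s$. For large $s$ the final correction therefore leaves the weighting non
negative, and positive on $S$. As the equations (\ref{err}) are rational, there is
a nearby rational solution with the same support.
\end{proof}

For the induction we must carry along one further property.

\begin{defn}
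A piece $H$ is \emph{good} if it is virtually special and the axis of every
loxodromic element contains edges $e_1,\ldots,e_k$ with the following property,
for some finite index subgroup $H'$:\\
$(*)$ each $H_{e_i}\cap H'$ injects into $H_1(H';\Q)$, and the subspaces that
they span have zero intersection.
\end{defn}

Note that $(*)$ passes to finite index subgroups of $H'$, and it implies that the
axis has trivial pointwise stabiliser.

\begin{prop}\label{base}
A linear piece with a flat structure is good.
\end{prop}
\begin{proof}
We can assume that the tree is not a point. We orient edges so that the defect is
the distribution from the block minus that from the torus.

Suppose that for each edge $e$ at $B$ we have a non negative rational finitely
supported measure $\mu_e$ on $\Lambda_T$, and that with some $\nu_B$ these make
(\ref{err}) vanish. We claim that some virtual class of $B$ has distributions
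$m\mu_e$ for some $m>0$, where as usual weight at zero is ignored. Indeed, fix $u$
with $\nu_B(u)>0$. The law of $x_e$ under $\mu_e$ conditioned on $\xi(t_e)=u$ has
mean zero. Apply Lemma \ref{one}(ii) to each $a_e$ and add the results, to get a
virtual class of $F_B$ whose values on the $a_e$ have these laws. Compose with the
projection $B\to F_B$ and add $u\beta_B$. The disjoint union over $u$, with
multiplicities giving weights proportional to $\nu_B(u)$, proves the claim.

Next fix $e$, and let $\omega$ be any finitely supported rational signed measure
on $\Q\lambda_e$ with total mass zero and mean zero. We show that $K_\Q$ contains
the vector which is $\omega$ at $e$ and zero elsewhere. Since virtual classes can
be rescaled, we can assume that $\omega$ is supported in $\Lambda_T$. Take a
weighting as in Lemma \ref{gauss} with $\mu_T\geq|\omega|$. Use $\mu_T+\omega$ on
the block side of $e$, and the measure of the adjacent torus for all other edges.
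This does not alter (\ref{err}), so the claim realises these measures on the
blocks. On each torus take the disjoint union of the homomorphisms $\xi$ with
multiplicities proportional to $\mu_T(\xi)$. After taking common multiples the
defect is a positive multiple of the required vector.

Now fix $B$, and let $\pi$ be the projection of $B$ to $A=F_B$. On the torus at $e$
this projection is $g\mapsto a_e^{\lambda_e(g)}$. So we can identify $\D$ with a
space of distributions at $e$, in such a way that a virtual homomorphism $\rho$ of
$F_B$, composed with $\pi$, has defect $D_\rho(a_e)$ there. Pushing the last
paragraph into cyclic subgroups of $A$ shows that $K_A$ contains $M$ in each of
these coordinates separately. By Lemmas \ref{one}(i) and \ref{pants}(i) the same is
true of $\ker h$. By Lemma \ref{pants}(ii) there is $k\in K_A$ such that
$\partial\pi+k$ is supported on the edges at $B$ and has all coordinates in
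$\ker h$. Thus
\[-\partial\pi=k-(\partial\pi+k)\in K_A,\]
and $\pi$ virtually extends by Lemma \ref{glue}.

Induce these extensions, one for each block, and take their product with $\chi$.
The target is virtually special and the map is injective on all vertex groups, so
the piece is virtually special by Proposition \ref{comb}.

Finally an axis passes through consecutive vertices $T_0,B,T_1,B',T_2$. The
generators of $T_0\cap F$ and $T_1\cap F$ do not commute, so by Hall's theorem
they have powers that are independent in the homology of a finite index subgroup
of $F_B$. Using $\chi$ and the extension of $\pi$, we find a finite index subgroup
$H'$ in whose rational homology $T_0$ and $T_1$ span planes meeting in the line of
$t_B$. We can arrange the same for $T_1,T_2$ and $t_{B'}$. As $t_B$ and $t_{B'}$
are independent in $T_1$, this gives $(*)$.
\end{proof}

\section{The case of higher degree}

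In this section $d\geq2$, and $\sigma_E,\tau_E$ always refer to edges of degree
$d$. Let $H$ be a good piece of level $d-1$, with tree $\T$. Its edge stabilisers
are separable by Lemma \ref{closed}. Consequently, if a subtree of $\T$ meets only
finitely many $H$-orbits of pairs of adjacent edges, then it and all its
translates immerse in $N\backslash\T$ for every sufficiently small finite index
normal subgroup $N$.

We use at one point the theorem of Dahmani, Hughes, Kudlinska and Touikan
\cite{dhkt} that free-by-cyclic groups are conjugacy separable.

\begin{lem}\label{sep}
The elements $\tau_E$ lying in $H$ are separated, and the subgroup which shows
this can be taken inside any given finite index subgroup.
\end{lem}
\begin{proof}
For small $N$ the translates of their axes give finitely many periodic reduced
paths in $N\backslash\T$. It is enough to find $N$ for which no path coming from
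$\tau_E$ agrees, up to a shift, with one coming from $\tau_{E'}^{\pm1}$, except
when $E=E'$ and the sign is positive. We can then finish with a cover of
$N\backslash\T$ given by Hall's theorem.

Suppose that some pair agrees for all $N$. Let $g$ and $g'$ be positive powers of
$\tau_E$ and $\tau_{E'}^{\pm1}$ with the same translation length $p$, and let
$(e_i)$ and $(e'_i)$ be their axes. For each $N$ there are $k\in H$ and a shift
$s$ with $ke'_{i+s}\in Ne_i$ for all $i$. Multiplying $k$ by a power of $g'$ we can
take $0\leq s<p$. By compactness, one $s$ and one element $k$ of the profinite
completion $\widehat H$ work for all $N$. Then $w=g^{-1}kg'k^{-1}$ fixes each
$Ne_i$, so it lies in the closure of every $H_{e_i}$.

These closures are the profinite completions of the $H_{e_i}$, so are torsion
free. Take $H'$ as in $(*)$. Since $\widehat\Z$ is flat over $\Z$, the closures of
the relevant groups $H_{e_i}\cap H'$ inject into the completion of
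$H_1(H';\Z)/\mbox{torsion}$ and their images have zero intersection. So a power of
$w$ is trivial, whence $w=1$.

Thus $g$ and $g'$ are conjugate in every finite quotient and therefore in $H$.
Applying $\chi$ shows that $g=\tau_E^n$ and $g'=\tau_{E'}^n$ for the same $n>0$. So
the sign is positive, and $E=E'$ by Lemma \ref{tau}(i).
\end{proof}

Lemma \ref{one} now allows us to spread out the values of a virtual class on
$\tau_E$. We also need to be able to concentrate them.

\begin{lem}\label{narrow}
There is a virtual class of $H$ such that every value on each $\tau_E\in H$ has
modulus at most $1/2$, whereas on each $\sigma_E\in H$ the mean modulus of the
values is at least $1$.
\end{lem}
\begin{proof}
Take $H'$ as in Lemma \ref{sep}, inside a normal subgroup for which $(*)$ holds on
the axes of the $\tau_E$. Then $(*)$ holds for $H'$ on all translates of these axes.
Let $Y=H'\backslash\T$ and $V=H_1(H';\Q)$, and let $V_e$ be the span of the edge
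group of $e\subset Y$. Each cycle $\ell$ round which an axis winds has
$\bigcap_{e\subset\ell}V_e=0$.

Fix a Euclidean norm and a full rational lattice in $V^*$. Let $\Xi$ be the set of
lattice points of norm at most $R$. Write $\xi\sim_e\xi'$ if $\xi$ and $\xi'$ agree
on $V_e$, and let $\sim_\ell$ be the equivalence relation on $\Xi$ generated by the
$\sim_e$ for $e\subset\ell$.

We first show that the barycentre $\bar\xi$ of a $\sim_\ell$-class has norm $O(1)$,
uniformly in $R$. Let $U_e\leq V^*$ be the annihilator of $V_e$. A $\sim_e$-class
is the set of points of a lattice coset in a round ball parallel to $U_e$, whose
centre is orthogonal to $U_e$. Its barycentre is within bounded distance of that
centre, by comparison with an integral. A $\sim_\ell$-class is a union of
$\sim_e$-classes, so the orthogonal projection of $\bar\xi$ to $U_e$ is bounded for
every $e\subset\ell$. These subspaces span $V^*$, which proves the assertion.

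Now let $Y'\to Y$ be a finite cover. For each edge $e'$ over $e$, choose a
permutation of $\Xi$ which preserves each $\sim_e$-class. These define a cover $Y''$
of $Y'$ with fibre $\Xi$, so each vertex $y$ of $Y''$ has a label $\xi_y\in\Xi$.
Pull the graph of groups of $H'$ back to $Y''$. On the vertex group at $y$ take the
homomorphism induced by $\xi_y$. These agree on edge groups, so we obtain a virtual
class by sending a closed path $g_1e_1g_2e_2\cdots$, with $g_i$ in the vertex group
at $y_i$, to $\sum_i\xi_{y_i}(g_i)$.

If a power of a conjugate of $\sigma_E$ lies in $H'$, then it is elliptic and is non
zero in $V$ because $\chi(\sigma_E)=1$. The labels over each vertex of $Y$ are
uniformly distributed on $\Xi$. So for large $R$ the mean modulus on $\sigma_E$ is
at least $cR$, with $c>0$ independent of all choices.

It remains to choose $Y'$ and the permutations so that the values on the $\tau_E$
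are $O(1)$; we can then take $R$ large and rescale. Fix $R$. There are finitely many
cyclically reduced words $g_1e_1\cdots g_me_m$ to consider, representing powers of
conjugates of the $\tau_E$ in $H'$. Each runs some number $r$ of times round an
embedded cycle $\ell$. Let $n$ be a large multiple of all these $r$, and let $Y'$ be
the cover with deck group $H_1(Y;\Z/n)$. An elevation of such a word to $Y'$ runs
once round an embedded cycle of length $n|\ell|$. The number of elevations through
an edge of $Y'$ is bounded independently of $n$.

Choose the permutations independently and uniformly at random. Fix an elevation, a
base point on it and a starting label $\xi$, and follow it once round. As its edges
are distinct the labels form a Markov chain, in which crossing an edge over $e$
replaces the label by a uniformly random member of its $\sim_e$-class. Each step
preserves the uniform measure on the $\sim_\ell$-class of $\xi$. The chain given by
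$m$ steps is irreducible and aperiodic on this class. By the large deviation bound
for finite Markov chains \cite[Section 3.1]{dz}, the sum $\sum\xi_{y_i}(g_i)$ along
the elevation is within $n$ of
\[\frac nr\,\bar\xi(g_1+\cdots+g_m)\]
except with probability exponentially small in $n$.

Call the elevation bad if this fails for some starting label. That event still has
exponentially small probability. It depends only on the permutations along the
elevation, so it is mutually independent of all but $O(n)$ of the other such events.
By the Lov\'asz local lemma \cite[Chapter 5]{as}, for large $n$ there is a choice with
no bad elevations. Every elevation to $Y''$ is a concatenation of passes round an
elevation in $Y'$, and each pass contributes $O(n)$ with a constant independent of
$R$. So all values on the $\tau_E$ are $O(1)$.
\end{proof}

\begin{prop}\label{step}
Let $J$ be a piece of level $d\geq2$ whose vertex groups are good. Then the identity
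map of each vertex group virtually extends to $J$, and $J$ is good.
\end{prop}
\begin{proof}
The coordinate of the defect at $E$ is $D(\sigma_E)-D(\tau_E)$. We first take $A=\Q$
and show that $K_\Q$ contains every vector whose coordinates have mean zero. Add
weight at $0$ so as to regard such a coordinate as a signed measure $\omega$ of total
mass zero. It is determined by
\[U_\omega(x)=\sum_y\omega(y)|x-y|,\]
which is piecewise linear with compact support.

Let $y\in\Q$, and let $p$ be a rational probability measure with mean $y$ supported on
two points either side of $y$. Apply Lemma \ref{one}(ii) to $\tau_E$ and the centred
version of $p$, then add $y\chi$. On the other vertex groups take the same number of
sheets, all equal to $y\chi$. By Lemmas \ref{tau}(ii) and \ref{sep}, the defect is a
positive multiple of $\delta_y-p$ at $E$ and is zero elsewhere. Now $-U_{\delta_y-p}$
is a tent function with arbitrary rational nodes, and any non negative rational
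piecewise linear function of compact support is a non negative combination of these.
So $K_\Q$ contains every vector whose coordinates all have $U\leq0$.

Next take the virtual classes of Lemma \ref{narrow}, form the disjoint union of each
with its negative, and equalise the numbers of sheets by taking multiples. Let $X$ and
$X'$ be the values on $\sigma_E$ and $\tau_E$ at random sheets. By symmetry
\[\mathbb E|x-X|=\mathbb E\max(|x|,|X|)\geq\max(|x|,1),\qquad
\mathbb E|x-X'|\leq\max(|x|,\tfrac12).\]
So every coordinate of this defect has $U\geq0$, with $U>0$ on $(-1,1)$. Given any
vector $\omega$ with coordinates of mean zero, we can rescale the classes and take a
multiple to get $k\in K_\Q$ with $U_\omega\leq U_k$ in each coordinate. Then
$\omega=k+(\omega-k)\in K_\Q$, as required.

Now let $\pi$ be the identity map of a vertex group $A$. Pushing into cyclic subgroups
shows that $K_A$ contains $M$ in each coordinate separately. By Lemmas \ref{one}(i) and
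\ref{pants}(i) the same holds for $\ker h$. By Lemma \ref{pants}(ii) there is $k\in K_A$
such that all coordinates of $\partial\pi+k$ lie in $\ker h$. As before
$-\partial\pi\in K_A$, so $\pi$ virtually extends. The product of the induced maps
$J\to A\wr S_n$ is injective on all vertex groups, and hence $J$ is virtually special by
Proposition \ref{comb}.

To check $(*)$, take any edge of an axis and its end corresponding to some $\tau_E$.
Let $H$ be the stabiliser of this vertex. The two edges of the axis that meet there have
stabilisers $\langle x\rangle$ and $\langle y\rangle$, where $x$ is conjugate to $\tau_E$
and $\chi(y)=1$. In the tree $\T$ of $H$ the element $x$ is loxodromic, and $y$ is either
elliptic or a conjugate of some $\tau_{E'}$. In the second case $y$ has a different axis.
Otherwise $x$ and $y$ would have a common power, as the axis has trivial pointwise
stabiliser, and the two edges would coincide by Lemma \ref{tau}(i).

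Choose $N$ so that the smallest subtree containing the axis of $x$, and that of $y$ if it
has one, immerses in $N\backslash\T$. In the free group $\pi_1(N\backslash\T)$ a power of
$x$ is non trivial, and a power of $y$ is either trivial or does not commute with it. By
Hall's theorem some finite index subgroup of $H$ has a homomorphism to $\Z$ which is non
zero on a power of $x$ and kills a power of $y$. Compose this with the virtual extension
of the identity of $H$. Together with $\chi$, it shows that powers of $x$ and $y$ are
independent in the homology of a finite index subgroup of $J$.
\end{proof}

\section{Virtually special free-by-cyclic groups}

\begin{thm}\label{main}
Let $F$ be a free group of finite rank, let $\alpha$ be a polynomially growing
automorphism of $F$ and let $G=F\rtimes_\alpha\Z$. The following are equivalent.\\
(i) A finite index subgroup of $G$ embeds in a finitely generated RAAG.\\
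(ii) $G$ acts freely on a finite dimensional \textnormal{CAT(0)} cube complex.\\
(iii) $G$ acts properly by semisimple isometries on a complete \textnormal{CAT(0)}
space.\\
(iv) $G$ is virtually residually finite rationally solvable (RFRS).\\
(v) Every cyclic subgroup of $G$ is a retract of a finite index subgroup.\\
(vi) Every linear piece, for one or equivalently any of the choices made in Section 2,
has a flat structure.
\end{thm}
\begin{proof}
If (vi) holds then every piece is good, by Propositions \ref{base} and \ref{step} and
induction on the level. The piece of top level has finite index in $G$, so (i) holds.

Given (i), the group $G$ embeds in $A\wr S_n$ for a RAAG $A$. So it acts properly on a
product of $n$ copies of the universal cover of the Salvetti complex, and freely because
it is torsion free. Automorphisms of finite dimensional CAT(0) cube complexes are
semisimple \cite{br}, so we have (ii) and (iii). Also (iv) follows from \cite{arf} and (v)
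from \cite{min}.

Under (ii) or (iii) every non trivial element acts as a hyperbolic isometry, so
Proposition \ref{nec} gives (vi). Under (iv) or (v) every non trivial element has a power
which is non zero in the rational homology of some finite index subgroup. Taking a
disjoint union, we get a virtual class $G\to\Q\wr S_n$ with a non zero value on each of the
finitely many $a_e$. This is an action on Euclidean $n$-space in which each $a_e$ is
hyperbolic, so Proposition \ref{nec} applies again.
\end{proof}

A proper cocompact action on a CAT(0) space is semisimple. So with \cite{dl,gh} we have
our answer to the question of Brady and Soroko.

\begin{co}
A \textnormal{CAT(0)} free-by-cyclic group which is not relatively hyperbolic is virtually
special, and in particular is linear over $\Z$.
\end{co}

Condition (vi) does not involve the edges of degree two or more, so a polynomially growing
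mapping torus is virtually special as soon as its linear pieces are. As an application,
Dison and Riley \cite{dr} showed that the hydra groups
\[\langle a_1,\ldots,a_k,t\mid t^{-1}a_1t=a_1,\ t^{-1}a_it=a_ia_{i-1}\ (i>1)\rangle\]
are CAT(0). These are 2-generator 1-relator groups, and the monodromy has growth of degree
$k-1$.

\begin{co}
All of the hydra groups are virtually special.
\end{co}

We finish with a family in which the criterion can be solved by hand.

\begin{co}
Let $F=F_0*\langle b_1,\ldots,b_n\rangle$. Suppose that $\alpha$ fixes $F_0$ pointwise and
sends $b_j$ to $b_jw_j$, where the $w_j$ are non trivial elements lying in pairwise non
conjugate maximal cyclic subgroups $\langle z_j\rangle$ of $F_0$. Then $F\rtimes_\alpha\Z$
is virtually special if and only if some homomorphism $F_0\to\R$ is positive on every $w_j$.
\end{co}
\begin{proof}
The group has a splitting as in Proposition \ref{lin}, which is all that Propositions
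\ref{nec} and \ref{base} use. There is one block
$(F_0*\langle b_jz_jb_j^{-1}:1\leq j\leq n\rangle)\times\langle t\rangle$, and there are tori
$\langle z_j,t\rangle$, each with two edges for which $t_e$ is $t$ and $tw_j^{-1}$. In a flat
structure these two elements have equal length, so
$\gamma_B(w_j)=\langle t,w_j\rangle=\frac12|w_j|^2>0$. Conversely, given $\gamma_B$ on $F_0$,
these equations and a large value of $\gamma_B(t)$ define the inner products. The remaining
equations just prescribe $\gamma_B$ on the free generators $b_jz_jb_j^{-1}$.
\end{proof}

When $F_0$ has rank 2 and $n=1$ this is the condition that Delage \cite{de} finds for being
CAT(0). For a general free-by-cyclic group, Theorem \ref{main} decides whether the peripheral
subgroups of the relatively hyperbolic structure in \cite{dl,gh} are virtually special. What
remains of the question of Brady and Soroko is whether this property passes from those
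subgroups to the whole group.

\end{document}
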